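# Non-trivial smooth time-changes of almost every nilflow have countable Lebesgue spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any compact nilmanifold, almost every nilflow has the following property: each of its smooth time-changes is either smoothly trivial or has Lebesgue spectrum of countable multiplicity. For almost every nilflow, in every dimension and step, this proves a conjecture made by Avila, Forni and Ulcigrai for Heisenberg nilflows. It also gives mixing of all non-trivial smooth time-changes, and smoothness of measurable solutions of the cohomological equation.

## 1. Introduction

Let $M=\Gamma\backslash G$ be a compact nilmanifold with Haar probability measure $\mu$. Elements of the Lie algebra $\mathfrak g$ are left-invariant vector fields, and $X\in\mathfrak g$ generates the nilflow $\phi_s(x)=\phi^X_s(x)=x\exp(sX)$. For almost every $X$ this flow is uniquely ergodic [AGH].

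Given a positive $\tau\in C^\infty(M)$ with $\int\tau\,d\mu=1$, the *time-change* $h_t$ is the flow of $X/\tau$. It preserves $\tau\mu$.

**Theorem 1.** *There is a set of $X\in\mathfrak g$ of full Lebesgue measure for which every such $\tau$ satisfies exactly one of the following.*

1. *$\tau-1=Xu$ for some $u\in C^\infty(M)$, and so $h_t$ is smoothly conjugate to the nilflow.*
2. *On the orthogonal complement of the constants in $L^2(\tau\mu)$, the flow $h_t$ has Lebesgue spectrum of countably infinite multiplicity.*

The full-measure set does not depend on $\tau$.

**Corollary.** *For these $X$, every smooth time-change that is not smoothly trivial is mixing, and every smooth function that is a measurable coboundary is a smooth coboundary.*

The first assertion is the Riemann–Lebesgue lemma. For the second, let $F$ be a smooth real measurable coboundary. The time-change given by $1+\epsilon F$ is isomorphic to the nilflow, which has non-constant eigenfunctions, so alternative 1 holds.

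For example, for almost every $\alpha$ the special flow over $(x,y)\mapsto(x+\alpha,y+x)$ with roof $2+\sin2\pi y$ has countable Lebesgue spectrum. It is a non-trivial time-change of a Heisenberg nilflow [AFU].

### Previous results

Kim [K] proves limit theorems and sublevel estimates for ergodic integrals of higher rank actions on Heisenberg nilmanifolds. As explained there, those tools were devised to study time-changes, which are trivial in higher rank. For flows, the best results I know of are the following.

* Avila, Forni and Ulcigrai [AFU] proved mixing for the non-trivial time-changes of Heisenberg nilflows in a dense class. They conjectured countable Lebesgue spectrum. They also asked about all smooth time-changes and about higher step (their Questions a–c and e).
* Ravotti [R], and then Avila, Forni, Ravotti and Ulcigrai [AFRU], extended mixing in a dense class to filiform nilflows and to all uniquely ergodic nilflows. Problems 1 and 2 of [AFRU] ask about general smooth time-changes and for a description of the measurably trivial ones.
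* For almost every nilflow on a three-dimensional Heisenberg nilmanifold, Forni and Kanigowski proved quantitative mixing for a generic class of time-changes [FK1], and weak mixing for all non-trivial smooth ones [FK2, Theorem 3.4]. They left absolute continuity of the spectrum open in [FK1].
* Countable Lebesgue spectrum is known for time-changes of horocycle flows and for some Kochergin flows [FU, FFK]. Those proofs need shear faster than $t^{1/2}$, which is not available here.

Thus the spectral statement is new even for the example above. Mixing for all non-trivial smooth time-changes is new even in dimension three.

Some condition on $X$ is necessary. Shklover's weakly mixing, non-mixing time-changes of Liouville flows on $\mathbb T^2$ (see the introduction of [FFK]) lift to Heisenberg time-changes that satisfy neither alternative. I do not obtain an explicit Diophantine condition or a polynomial rate of mixing.

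### Method

We bound the dyadic pieces of a spectral measure in $L^1$, rather than bounding correlations in $L^2$. This allows us to discard sets of logarithmically small measure. Each piece is an oscillatory integral over two transverse directions, whose phase is an ergodic integral of $\tau$ between times $a$ and $b$. We show that at any stationary point one of the endpoints $a,b$ lies in a small set.

For stationary points of bounded order this is a Sard-type statement. At a point that is flat to a high order $r$, the endpoint $a$ lies in one of a few thin level sets of the ergodic integral of the $r$-th central derivative of $\tau$. We prove that these level sets are porous, with constants independent of the function and hence of $r$. This uniformity comes from the square function estimate of Guth, Wang and Zhang [GWZ], the only deep result we use.

The induction on the step follows the scheme of [AFRU]. The use of thin flow boxes to determine the multiplicity follows [FU, FFK].

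## 2. Ergodic integrals

Write $e(t)=e^{2\pi it}$ and $S_sF(x)=\int_0^sF(\phi_ux)\,du$. The $C^m$ norms are defined by left-invariant vector fields. Let $\mathfrak g=\mathfrak g_1\supset\dots\supset\mathfrak g_\nu\ne0$ be the lower central series. Until Section 6 we assume $\nu\ge2$.

The central torus $\exp\mathfrak g_\nu/(\Gamma\cap\exp\mathfrak g_\nu)$ gives a decomposition $L^2(M)=\bigoplus_\lambda L^2_\lambda$. Here $\lambda$ runs over a lattice in $\mathfrak g_\nu^*$, and $F(x\exp W)=e(\lambda(W))F(x)$ for $F\in L^2_\lambda$ and $W\in\mathfrak g_\nu$. Write $F=\sum F_\lambda$ and $\Pi F=F_0$.

The bilinear form $\lambda([X,Y])$ on $\mathfrak g\times\mathfrak g_{\nu-1}$ has norm $\gtrsim|\lambda|$. In a fixed ball, the set where its modulus is at most $\delta$ therefore has measure $O(\delta^{1/2})$. By Borel–Cantelli and Fubini we can fix a unit vector $Y\in\mathfrak g_{\nu-1}$ and an exponent $m_0$ such that, with
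$$Z=[X,Y],\qquad k_\lambda=\lambda(Z),$$
almost every $X$ belongs to one of the sets
$$\mathcal D_L=\{X:\ |X|\le L,\ \ |k_\lambda|\ge L^{-1}|\lambda|^{-m_0}\text{ for all }\lambda\ne0\},\qquad L\in\mathbb N .$$

Constants may depend on $M,Y,L$ unless they are called absolute. Since $\|F_\lambda\|_{C^m}\lesssim|\lambda|^{-A}\|F\|_{C^{m+A}}$, powers of $|\lambda|$ and $1/|k_\lambda|$ can be absorbed by increasing $m$. We do this freely in this section.

The vector $Z$ is central, and it does not change when a multiple of $Y$ is added to $X$. The Campbell–Hausdorff formula gives
$$\phi_s^{X-2wY}\big(x\exp(zZ-yY)\big)=\phi_s^X(x)\exp\big(-(y+2ws)Y+(z+ys+ws^2)Z\big).\tag{1}$$
The formula
$$(z,y,w)\cdot(x,X)=\big(x\exp(zZ-yY),\,X-2wY\big)\tag{2}$$
defines an action of $\mathbb R^3$ on $M\times\mathfrak g$ that preserves $\mathbf m=\mu\times\mathrm{Leb}$.

### Second moments

By (1), $Y(F\circ\phi_s)=((Y-sZ)F)\circ\phi_s$. Integration by parts gives, for $F\in L^2_\lambda$,
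$$|\langle F\circ\phi_s,F\rangle|\lesssim_A(1+|k_\lambda s|)^{-A}\|F\|^2_{C^A}.\tag{3}$$
For $X\in\mathcal D_L$ and smooth $F$ with $\Pi F=0$, define
$$\sigma_X^2(F)=\int_{\mathbb R}\langle F\circ\phi_s,F\rangle\,ds=\lim_{\ell\to\infty}\ell^{-1}\|S_\ell F\|_2^2=\sum_\lambda\sigma_X^2(F_\lambda).$$
Then $\sigma_X$ is a seminorm and $\sigma_X(F)\lesssim\|F\|_{C^m}$. Truncating the integral at $|s|=|w|^{-1/4}$ and using (1), we get
$$|\sigma^2_{X+wY}(F)-\sigma^2_X(F)|\lesssim|w|^{1/4}\|F\|_{C^m}^2\qquad(|w|\le1).\tag{4}$$

Let $\beta_\ell(X)$ be the supremum of $\|S_\ell F\|_2^2$ over all $F$ of mean zero with $\|F\|_{C^m}\le1$. Then
$$\beta_\ell(X)\lesssim_X\ell\ \text{ for a.e. }X,\qquad\int_{|X|\le L}\beta_\ell(X)\,dX\lesssim\ell^{3/2}.\tag{5}$$
To see this, view $\Pi F$ as a function on the quotient nilmanifold of step $\nu-1$ and decompose it in the same way. Continue down to the maximal torus, where we put $k_\lambda=\lambda(X)$. By (3), or by direct integration on the torus, each component satisfies
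$$\|S_\ell F_\lambda\|_2^2\lesssim\min(\ell^2,\ell/|k_\lambda|)\,\|F_\lambda\|_{C^2}^2 .$$
The first bound follows. For the second, the minimum is at most $\ell^{3/2}|k_\lambda|^{-1/2}$. Also $\int_{|X|\le L}|k_\lambda|^{-1/2}dX\lesssim|\lambda|^C$, because $k_\lambda$ is a linear form in $X$ of norm $\gtrsim|\lambda|^{-C}$.

The next lemma is a form of a theorem of Flaminio and Forni [FF]. We include a proof.

**Lemma 2.** *If $X\in\mathcal D_L$, $F$ is smooth, $\Pi F=0$ and $\sigma_X(F)=0$, then $F=XU$ with $U$ smooth.*

*Proof.* It suffices to treat $F\in L^2_\lambda$ with estimates uniform in $\lambda$. By the Stone–von Neumann theorem, $L^2_\lambda\cong L^2(\mathbb R;\mathcal K)$ for a Hilbert space $\mathcal K$, with $X=d/du$ and $Y=2\pi ik_\lambda u$. Smooth functions on $M$ become Schwartz functions, with seminorms bounded by $C^m$ norms. Since $\sigma_X(F)=|\int F(u)\,du|=0$, the function
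$$U(u)=\int_{-\infty}^0F(u+s)\,ds=-\int_0^\infty F(u+s)\,ds$$
lies in $L^2$ and solves $XU=F$.

For a left-invariant differential operator $D$, we have $D(F\circ\phi_s)=(D_sF)\circ\phi_s$ with $D_s$ polynomial in $s$. Put
$$U_D^-(u)=\int_{-\infty}^0(D_sF)(u+s)\,ds,\qquad U_D^+(u)=-\int_0^\infty(D_sF)(u+s)\,ds.$$
Both functions have polynomial growth, and $\langle U_D^\pm,F'\rangle=\langle U,D^*F'\rangle$ for all $F'\in C^\infty(M)\cap L^2_\lambda$.

Such $F'$ are dense. They are also stable under multiplication by $C_c^\infty$ functions of $u$, since this is a Schwartz convolution along $Y$. Hence $U_D^+=U_D^-$. But $U_D^\pm$ decays rapidly as $u\to\pm\infty$. So $\|DU\|_2\lesssim_D\|F\|_{C^{m(D)}}$ for every $D$, and $U$ is smooth. ∎

### Fourth moments

**Lemma 3.** *There are $m$ and $c>0$ with the following property. Let $\lambda\neq0$ and $F\in L^2_\lambda$ with $\|F\|_{C^m}\le1$. For a real $C^1$ function $P$, put $b(s)=F(\phi_sx)e(k_\lambda P(s))$. Then, uniformly in $\lambda$ and $P$,*
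$$\int_{M\times\mathcal D_L}\Big|\int_0^\ell b(s)\,ds\Big|^4d\mathbf m\lesssim\ell^2.\tag{6}$$
*If $1\le\ell^{1/2}\le\ell'\le\ell$ and $|P'|\le\ell^{-1/2}$ on $[0,\ell]$, then*
$$\int_{M\times\mathcal D_L}\bigg|\iint_{\substack{s,s'\in[0,\ell]\\|s-s'|\le\ell'}}b(s)\overline{b(s')}\,ds\,ds'-\ell\sigma_X^2(F)\bigg|^2d\mathbf m\lesssim\ell\ell'+\ell^{2-c}.\tag{7}$$

*Proof.* Let $\rho_0(X)\ge0$ be a smooth compactly supported function equal to $1$ for $|X|\le L$. Let $\rho_1(Z)$ be any function bounded by $1$ that vanishes unless the inequalities on $k_\lambda$ defining $\mathcal D_L$ hold. Put
$$c(t,u,u')=\int F(\phi_{t+u}x)\,\overline{F(\phi_tx)}\,\overline{F(\phi_{u'}x)}\,F(x)\,\rho_0(X)\rho_1(Z)\,d\mathbf m .$$

Apply the transformation $(0,y,w)$ of (2), and average over $(y,w)$ against a fixed bump function. By (1) this produces the phase
$$k_\lambda\big(y(u-u')+w(2tu+u^2-u'^2)\big).$$
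Each $y$-derivative of the amplitude costs $O(1)$. Each $w$-derivative costs $O(\Delta)$, where $\Delta=1+|t|+|u|+|u'|$. We have $|u^2-u'^2|\le\Delta|u-u'|$ and $\min(|t|,|u|)\lesssim1+|u-u'|+|tu|/\Delta$. Integration by parts in $y$ or $w$ therefore gives
$$|c(t,u,u')|\lesssim\big(1+|u-u'|+\min(|t|,|u|)\big)^{-10}.\tag{8}$$

The factors $e(k_\lambda P(s))$ can be absorbed into $\rho_1$. Expanding the fourth power and integrating (8) proves (6).

For (7), let $1\le\ell_0\le\ell^{1/2}$. By (8), the part of the double integral with $|s-s'|>\ell_0$ has mean square $O(\ell\ell'+\ell^2/\ell_0)$. The remaining part equals
$$\int_{|u|\le\ell_0}S_\ell\big((F\circ\phi_u)\bar F\big)\,du+O(\ell_0^2\ell^{1/2}).$$
The $C^m$ norms of $F\circ\phi_u$ grow polynomially in $u$. By (5) and (3), this expression differs from $\ell\sigma_X^2(F)$ by $O(\ell_0^C\ell^{3/4}+\ell/\ell_0)$ in $L^2(M\times\mathcal D_L)$. Take $\ell_0$ to be a small power of $\ell$. ∎

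Define
$$\mathcal M_\ell(x,X)=\sup\left\{\frac{|S_{u\ell}F(x)-S_{u'\ell}F(x)|}{\ell^{1/2}|u-u'|^{1/5}}:\ u\ne u'\in[-3,3],\ \Pi F=0,\ \|F\|_{C^m}\le1\right\}.$$
For $m$ large enough,
$$\int_{M\times\mathcal D_L}\mathcal M_\ell^4\,d\mathbf m\lesssim1.\tag{9}$$
For a single $F$ this follows from (6) and Kolmogorov's continuity criterion. To take the supremum, expand $F$ in a real eigenbasis $(F^{(i)})$ of $\ker\Pi$ for a left-invariant Laplacian, ordered by eigenvalue. We may take each $F^{(i)}$ in some $L^2_\lambda+L^2_{-\lambda}$, and then $|\lambda|\lesssim i$. The norms of $F^{(i)}$ grow polynomially in $i$. The coefficients of $F$ decay faster than any prescribed power of $i$ once $m$ is large, so the bounds can be summed.

We now fix $m$ large enough for (4)–(9).

## 3. An estimate for the cone with no loss

Put $\gamma(u)=(1,u,u^2)$. For a dyadic interval $\theta\subset[0,1]$, let $\mathcal C_\theta=\{k\gamma(u):1\le k\le2,\ u\in\theta\}$. After a linear change of variables, [GWZ, Theorem 1.1] states the following. If $\hat g_\theta$ is supported within distance $4^{-i}$ of $\mathcal C_\theta$ for each $\theta$ of length $2^{-i}$, then for every $\epsilon>0$
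$$\Big\|\sum_\theta g_\theta\Big\|_{L^4(\mathbb R^3)}^4\le C_\epsilon2^{\epsilon i}\Big\|\sum_\theta|g_\theta|^2\Big\|^2_{L^2(\mathbb R^3)}.\tag{10}$$

For $\xi\in\mathbb R^3$ put $P_\xi(u)=\xi_1u^2-2\xi_2u+\xi_3$. We will use the elementary bound
$$|\{u\in[0,1]:|P_\xi(u)|\le t\}|\lesssim(t/|\xi|)^{1/2}.\tag{11}$$

The next lemma removes the loss in (10) when the energy is evenly spread over the sectors. Its proof uses a high–low frequency decomposition, as in [GWZ].

**Lemma 4.** *Let $j_0$ and $1/\delta$ exceed a suitable absolute constant. For dyadic $\theta\subset[0,1]$, let $g_\theta$ be Schwartz functions, additive under bisection of $\theta$, with $\hat g_\theta$ supported within $\delta^34^{-j_0}$ of $\mathcal C_\theta$. Put $a_j=\sum_{|\theta|=2^{-j}}\|g_\theta\|_4^4$. Suppose that*

1. *$a_j\le2^{-3j/4}$ for $j>j_0$;*
2. *$\big\|\widehat{|g_\theta|^2}\big\|_{L^2(|\xi|\le\delta)}\le|\theta|$ whenever $|\theta|\ge4^{-j_0}$.*

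*Then $a_j\le C2^{-3j/4}$ for all $j\geq0$, with $C$ absolute.*

*Proof.* Let $i_0\le j_0$ be a large absolute constant, chosen below. Fix $\theta=[u_0,u_0+2^{-j}]$ with $j\le j_0$. We claim that
$$\|g_\theta\|_4^4\lesssim2^{i_0/8}\bigg(|\theta|^2+\sum_{i\ge i_0}2^{i/2}\sum_{\substack{\theta'\subset\theta\\|\theta'|=2^{-i}|\theta|}}\|g_{\theta'}\|_4^4\bigg),\tag{12}$$
with an absolute constant independent of $i_0$.

The map $\xi\mapsto(\xi_1,\,2^j(\xi_2-u_0\xi_1),\,4^jP_\xi(u_0))$ takes $\mathcal C_\theta$ to $\mathcal C_{[0,1]}$. It has norm $O(4^j)$ and a bounded inverse. Rescale the functions by this map, preserving their $L^4$ norms. The supports now have thickness $O(\delta^3)$.

Let $\mathcal Q=\sum|g_{\theta'}|^2$, summed over the $2^{i_0}$ equal subintervals of $\theta$. By hypothesis 2, $\hat{\mathcal Q}$ has $L^2$ norm at most $2^{-j}$ on a ball $|\xi|\le c\delta$. Cover the remaining frequencies by the regions
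$$O_{i_0}=\{|\xi|>2^{-i_0}/20\},\qquad O_i=\{2^{-i}/20<|\xi|\le2^{-i}/10\}\quad(i>i_0,\ 2^{-i}\gtrsim\delta).$$

On $O_i$, expand $\mathcal Q$ as a sum of products $g_{\theta'}\overline{g_{\theta''}}$, where the intervals have rescaled length $2^{-i}$. A frequency of such a product has the form $\xi=k'\gamma(u')-k''\gamma(u'')+O(\delta^3)$ with $u'\in\theta'$, $u''\in\theta''$ and $k',k''\in[1,2]$. Since
$$\xi_2-u''\xi_1=k'(u'-u'')+O(\delta^3),$$
only equal or adjacent intervals contribute on $O_i$. For these,
$$P_\xi(u)=k'(u-u')^2-k''(u-u'')^2+O(\delta^3)=O(4^{-i})\qquad\text{for all }u\in\theta'.$$
By (11), each $\xi\in O_i$ lies in the spectrum of $O(2^{i/2})$ products. Cauchy–Schwarz and Plancherel give
$$\int_{O_i}|\hat{\mathcal Q}|^2\lesssim2^{i/2}\sum_{\theta'}\|g_{\theta'}\|_4^4 .$$
Together with (10) for $\epsilon=1/8$, this proves (12).

The number $K=\sup_j2^{3j/4}a_j$ is finite by hypothesis 1. Summing (12) over $\theta$ gives
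$$K\le1+C2^{i_0/8}\big(1+2^{-i_0/4}K\big).$$
Choose $i_0$ so that $C2^{-i_0/8}\le1/2$. ∎

## 4. Porosity of the level sets of ergodic integrals

From now on $N$ is a large integer,
$$T=2^N,\qquad\Lambda=2^{\lfloor\sqrt N\rfloor}.$$
Thus any fixed power of $N$ is $o(\Lambda)$, and any fixed power of $\Lambda$ is $T^{o(1)}$.

Let $\mathcal F_N$ be the set of real functions $F=\sum_{0<|\lambda|\le N}F_\lambda$ with $\|F\|_{C^m}\le2$. Put
$$\Omega_L=\Omega_L(F)=\{X\in\mathcal D_L:\sigma_X(F)\ge1/L\}.$$
By (4), adding $wY$ with $|w|\le T^{-1/4}$ maps $\Omega_L$ into $\Omega_{L+1}$ when $N$ is large.

Let $q$ be a power of $2$. For an interval $I$, let $I^-$ and $I^+$ be the first and last of its $q$ equal parts. Define
$$\operatorname{gap}_F(I;x,X)=|I|^{-1/2}\inf_{s\in I^-,\ s'\in I^+}|S_sF(x)-S_{s'}F(x)|.$$

**Lemma 5.** *There are absolute constants $q$ and $c_1>0$ with the following property. Let $F\in\mathcal F_N$ and $T^{1/2}\le\ell\le T$. For all $(a,x,X)\in[0,1]\times M\times\Omega_L$ outside a set of measure $O(\Lambda^{-1})$, the inequality*
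$$\operatorname{gap}_F\big([-a\ell,(1-a)\ell];\,x,\,X-2wY\big)\ge4/N$$
*holds for a proportion at least $c_1$ of the $w$ with $|w|\le\Lambda^{402}\ell^{-2}$.*

*Proof.* For $v=(z,y,w)$, let $v*(x,X)$ denote the action (2) of $(z,y/\ell,w/\ell^2)$. Fix a Schwartz function $\psi$ on $\mathbb R^3$ with $\|\psi\|_4=1$ and spectrum in the unit ball. Put $R=\Lambda^{400}$ and $\psi_R(v)=R^{-3/4}\psi(v/R)$. Let $\mathbf E$ denote expectation with respect to $|\psi_R(v)|^4dv$.

*Step 1: a model with spectrum on the cone.* Define
$$f_{\lambda,\theta}(v)=\ell^{1/2}\int_\theta F_\lambda(\phi_{u\ell}x)\,e(k_\lambda v\cdot\gamma(u))\,du,\qquad f_\theta=\sum_\lambda f_{\lambda,\theta}.$$
By (1), the value of $\ell^{-1/2}S_{u\ell}F$ at $v*(x,X)$ is
$$f_{[0,u]}(v)+O(|v|\ell^{-1/2}),\qquad0\le u\le1.\tag{13}$$

There are at most $N^C$ characters involved. They satisfy $N^{-C}\le|k_\lambda|\le N^C$, and distinct $k_\lambda$ are $N^{-C}$-separated. For $K\in2^{\mathbb Z}$, let $f_\theta^K$ be the sum of the $f_{\lambda,\theta}$ with $K\le k_\lambda<2K$. Only $O(\log N)$ values of $K$ occur, and $f_\theta=2\operatorname{Re}\sum_Kf^K_\theta$.

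Write $|f_{\lambda,\theta}|^2$ as a double integral in $(u,u')$, and let $V_{\lambda,\theta}$ be the part with $|u-u'|\le\Lambda^{-102}$. Then
$$|f^K_\theta|^2-\sum_{K\le k_\lambda<2K}V_{\lambda,\theta}\quad\text{and}\quad|f_\theta|^2-\sum_\lambda V_{\lambda,\theta}\quad\text{have spectrum in }\{|\xi|\ge N^{-C}\Lambda^{-102}\}.\tag{14}$$

Put $2^{j_0}=\Lambda^{16}$, $\sigma_\lambda=\sigma_X(F_\lambda)$ and $\sigma=\sigma_X(F)$. Outside a set $\mathcal E\subset M\times\Omega_{L+1}$ of measure $O(\Lambda^{-1})$, the following hold for all $K$ and $\lambda$:
$$\sum_{|\theta|=2^{-j}}\mathbf E|f^K_\theta|^4\le\Lambda^{-2}2^{-3j/4}\qquad(j>j_0),\tag{15}$$
$$\mathbf E\big|V_{\lambda,\theta}-\sigma_\lambda^2|\theta|\big|^2\le\Lambda^{-4}|\theta|^2\qquad(\theta\text{ dyadic},\ |\theta|\ge\Lambda^{-32}).\tag{16}$$
Indeed, by (6) and Markov's inequality, (15) fails on a set of measure $O(N^C\Lambda^22^{-j_0/4})=O(N^C\Lambda^{-2})$. By (7), the left side of (16) has integral $O(\Lambda^{-102})$; the region $|v|>\ell^{1/4}$ is negligible because $\psi$ is Schwartz. So each of the $O(N^C\Lambda^{32})$ inequalities (16) fails on a set of measure $O(\Lambda^{-34})$.

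*Step 2: a gap occurs with probability bounded below.* Fix $(x,X)\notin\mathcal E$, and put $s_K^2=\Lambda^{-1}+\sum_{K\le k_\lambda<2K}\sigma_\lambda^2$. Dilate the functions $s_K^{-1}\psi_Rf_\theta^K$ so as to divide their frequencies by $K$, preserving $L^4$ norms. Lemma 4 applies to them with $\delta=\Lambda^{-103}$. The thickness is $1/(KR)\le\delta^34^{-j_0}$, hypothesis 1 follows from (15), and hypothesis 2 follows from (14) and (16). Hence
$$\sum_{|\theta|=2^{-j}}\mathbf E|f_\theta^K|^4\le Cs_K^42^{-3j/4}.$$

The Littlewood–Paley inequality in the first variable gives $\|\psi_Rf_\theta\|_4^2\le C\sum_K\|\psi_Rf^K_\theta\|_4^2$. Since $\sum_Ks_K^2\le\sigma^2$ for large $N$, Minkowski's inequality yields
$$\sum_{|\theta|=2^{-j}}\mathbf E|f_\theta|^4\le C\sigma^42^{-3j/4}\qquad(j\ge0),\tag{17}$$
with $C$ absolute.

By (14) and (16), $\mathbf Ef_{[0,1]}^2=\sum_\lambda\mathbf EV_{\lambda,[0,1]}\ge\sigma^2/2$. By the Paley–Zygmund inequality, $|f_{[0,1]}|\ge\sigma/2$ with probability at least $3c_2$, for an absolute $c_2>0$.

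The oscillation of $u\mapsto f_{[0,u]}$ on any dyadic interval of length $1/q$ is at most
$$2\sum_{2^j\ge q}\ \max_{|\theta|=2^{-j}}|f_\theta|.$$
By (17), this quantity has $L^4$ norm at most $C\sigma q^{-3/16}$. Choose an absolute $q$ so that it exceeds $\sigma/8$ with probability at most $c_2$. The model then has a gap of at least $\sigma/4$ with probability at least $2c_2$.

Let $U$ be the indicator of $\{X\in\mathcal D_{L+2},\ \operatorname{gap}_F([0,\ell];x,X)\ge4/N\}$, and put $\mathsf AU(x,X)=\mathbf E\,U(v*(x,X))$. By (13),
$$\mathsf AU\ge c_2\quad\text{on }(M\times\Omega_{L+1})\setminus\mathcal E.\tag{18}$$

*Step 3: restriction to a line.* This step is a quantitative form of the ergodicity of almost every one-parameter subgroup [PS]. Let $\mathsf A_a$ be the operator that averages over $v=w(a^2,-2a,1)$ with $|w|\le R\Lambda^2$.

Apply the spectral theorem to the action $*$ on $L^2(\mathbf m)$. The multiplier of $1-\mathsf A$ is $O(\min(1,R|\xi|))$. The multiplier of $\mathsf A_a$ is $O\big((1+R\Lambda^2|P_\xi(a)|)^{-1}\big)$. By (11),
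$$\int_0^1\|\mathsf A_a(1-\mathsf A)U\|_2^2\,da\lesssim\sup_\xi\frac{\min(1,R|\xi|)^2}{(R\Lambda^2|\xi|)^{1/2}}\le\Lambda^{-1}.$$
By (18), $\mathsf A_a\mathsf AU\ge c_2(1-\mathsf A_a1_{\mathcal E})$ on $M\times\Omega_L$. Hence $\mathsf A_aU\ge c_1:=c_2/2$ on $[0,1]\times M\times\Omega_L$, outside a set of measure $O(\Lambda^{-1})$.

By (1), the perturbations $w(a^2,-2a,1)$ fix the point of the orbit at time $a\ell$. The measure-preserving substitution $x\mapsto\phi_{-a\ell}x$ now gives the lemma. ∎

Put $c_0=c_1/2$. We fix absolute constants $d,r,\varepsilon$ in this order. Choose $d\ge2$ with
$$(1-1/q)^{c_0(d-1)}\le q^{-2},\qquad\text{and put }r=2d+1.\tag{19}$$
Set
$$n=\lfloor\varepsilon N\rfloor,\qquad\eta=q^{-n},\qquad\kappa_r=\eta^{d+1},\qquad\kappa_j=\kappa_{j+1}^{30}\ \ (1\le j<r),\qquad\kappa=\kappa_1,$$
where $\varepsilon>0$ is so small that $\kappa\ge T^{-1/100}$. In particular $q^{dn}\le T^{1/2}$.

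Let $I_j(a)$ be the $q$-adic interval of length $q^{-j}$ containing $a\in[0,1)$. Call $(a,x,X)$ *$t$-porous for $F$* if $\operatorname{gap}_F(TI_j(a);x,X)\ge t$ for at least $c_0(d-1)n$ of the indices $j\in(n,dn]$.

**Proposition 6.** *For almost every $X$, the following hold.*

1. *$\int_M\mathcal M_T^4\,d\mu\le N^2$ for all large $N$.*
2. *For every real $F\in C^\infty(M)$ with $\Pi F=0$ and $\sigma_X(F)>0$, and all large $N$, the set of $(a,x)$ such that $(a,x,X)$ is not $1/N$-porous for $F$ has measure at most $N^{-30}$.*

*Proof.* Part 1 follows from (9) and Borel–Cantelli.

For part 2, first fix $F\in\mathcal F_N$. We claim that the points of $[0,1)\times M\times\Omega_L$ that are not $3/N$-porous have measure $O(e^{-c\sqrt N})$.

After the substitution $x\mapsto\phi_{-aT}x$, the interval $TI_j(a)$ becomes $[-a'\ell,(1-a')\ell]$. Here $\ell=q^{-j}T$, and $a'$ is the fractional part of $q^ja$, which is uniformly distributed. Split $(n,dn]$ into residue classes modulo an integer comparable to $\sqrt N$. We can arrange that each class gives lengths $\ell_1<\dots<\ell_p$ with $p\asymp\sqrt N$ and $\ell_{i+1}\ge\Lambda^{202}\ell_i$.

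Fix one class. Let $w_i$ be independent and uniform on $|w_i|\le\Lambda^{402}\ell_i^{-2}$. For $X\in\Omega_{L+1}$ put $X_i=X-2(w_1+\dots+w_i)Y$, so that $X_i\in\Omega_{L+2}$. Let $E_i$ be the event that the $i$-th gap, computed with $X_i$, is at least $4/N$.

Given $a,x,X,w_1,\dots,w_{i-1}$, the event $E_i$ has probability at least $c_1$, unless $(a',x,X_{i-1})$ is exceptional in Lemma 5. By the Azuma–Hoeffding inequality, at least $c_0p$ of the $E_i$ occur, outside a set of measure $O(p\Lambda^{-1}+e^{-cp})$.

We have $X_p=X_i-2w'Y$ with $|w'|\le2\Lambda^{-2}\ell_i^{-2}$. By (1),
$$F_\lambda(\phi_s^{X_p}x)=e(k_\lambda w's^2)F_\lambda(\phi_s^{X_i}x)+O(|w's|).$$
Integration by parts in $s$ shows that replacing $X_i$ by $X_p$ changes the $i$-th gap by
$$O\big(N^C\Lambda^{-2}(1+\mathcal M_{\ell_i}(x,X_i))\big).$$
By (9), this is less than $1/N$ outside a set of measure $O(\Lambda^{-4})$.

For fixed $w_1,\dots,w_p$, the map $X\mapsto X_p$ is a translation, and the image of $\Omega_{L+1}$ contains $\Omega_L$. So at least $c_0p$ gaps in the class are at least $3/N$, outside a subset of $[0,1)\times M\times\Omega_L$ of measure $O(e^{-c\sqrt N})$. Summing over the classes proves the claim.

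We now treat all $F$ at once. Let $\mathcal B$ be the real unit ball of $\ker\Pi$ in $C^{m'}$, with $m'$ large. Keep the first $N^{1/4}$ terms of the eigenfunction expansion used for (9), and round the coefficients to multiples of $N^{-C}$. This gives a subset of $\mathcal F_N$ with at most $\exp(N^{1/3})$ elements that approximates every element of $\mathcal B$ within $N^{-20}$ in $C^m$.

Discard the exceptional sets of all these functions, taken with $L+1$ in place of $L$. Also discard the sets where $\mathcal M_{q^{-j}T}(\phi_{aT}x,X)>N^{10}$ for some $j\in(n,dn]$. The total measure discarded is $O(N^{-39})$. On the rest of $[0,1)\times M\times\mathcal D_L$, the approximation changes each gap by $O(N^{-10})$. So every remaining point is $1/N$-porous for every $F\in\mathcal B$ with $\sigma_X(F)\ge1/L$.

By Markov's inequality and Borel–Cantelli, for almost every $X\in\mathcal D_L$ the discarded set has $X$-section of measure at most $N^{-30}$ for all large $N$. Finally, any $F$ in part 2 equals $tF'$ with $t\ge1$ and $F'\in\mathcal B$, and $\sigma_X(F')\geq1/L$ for large $L$. ∎

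## 5. The oscillatory estimate

Fix $X\in\bigcup_L\mathcal D_L$ satisfying Proposition 6. In this section we assume
$$\sigma_X(\tau-\Pi\tau)>0.\tag{20}$$
Then $\sigma_X^2(Z^r\tau)=\sum_{\lambda\neq0}(2\pi k_\lambda)^{2r}\sigma_X^2(\tau_\lambda)>0$. Constants may now depend on $X$ and $\tau$.

For $p=(y,z)$ put $x_p=x\exp(zZ-yY/T)$, so that
$$\phi_{uT}(x_p)=\phi_{uT}(x)\exp\big(-yY/T+(z+yu)Z\big).\tag{21}$$
For $a,b,u\in[0,3]$, $j\ge1$ and a polynomial $P$, define
$$\Phi_{a,b}(p)=T^{-1/2}\int_{aT}^{bT}\tau(\phi_sx_p)\,ds,\qquad B_j(u,p)=T^{-1/2}S_{uT}(Z^j\tau)(x_p),\qquad\mathcal I_j[P]=\int_a^bP(u)\,dB_j(u,p).$$
By (21),
$$\nabla_p\Phi_{a,b}=(\mathcal I_1[u],\mathcal I_1[1])+O(T^{-1/2}),\qquad\nabla_p\mathcal I_j[P]=(\mathcal I_{j+1}[uP],\mathcal I_{j+1}[P])+O(T^{-1/2}).\tag{22}$$
The $p$-derivatives of the error terms are also $O(T^{-1/2})$.

Put $H=N^{10}$. Call $x$ *good* if both of the following hold.

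* **(G1)** For $1\le j\le r+1$ and $|p|\le3$, the function $B_j(\cdot,p)$ has $\frac15$-Hölder norm at most $H$ on $[0,3]$.
* **(G2)** The set of $(a,p)$ with $|p|\le2$ for which $(a,x_p,X)$ is not $1/N$-porous for $Z^r\tau$ has measure at most $N^{-4}$.

The points that are not good have measure $O(N^{-26})$. For (G2), this follows from part 2 of Proposition 6, since $x\mapsto x_p$ preserves $\mu$. For (G1), use (21) and the embedding $W^{1,4}\subset L^\infty$ in the variable $p$. They bound the fourth power of the largest Hölder norm by $C\int_{|p|\le4}(1+\mathcal M_T(x_p,X))^4\,dp$, and part 1 of Proposition 6 applies.

**Lemma 7.** *For good $x$ there are sets $E,E'\subset[0,3]\times\{|p|\le2\}$ of measure $O(N^{-4})$ with the following property. Suppose that $a\in[0,1)$, $b-a\in[\frac12,2]$, $|p|\le1$ and $|\nabla\Phi_{a,b}(p)|\le\kappa/2$. Then either $(a,p')\in E$ for all $|p'-p|\le\kappa^2$, or $(b,p')\in E'$ for all $|p'-p|\le\kappa^2$.*

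*Proof.* Let $D_j=\max_{0\le i\le j}|\mathcal I_j[u^i]|$ at $(a,b,p)$. By (22), $D_1\le\kappa_1$. So one of the following two cases occurs.

*Case 1: $D_j\le\kappa_j$ and $D_{j+1}>\kappa_{j+1}$ for some $1\le j<r$.*

Every monomial of degree at most $j+1$ is a bounded linear combination of the polynomials $(u-a)u^i$ and $(u-b)u^i$ with $0\le i\le j$. So $|\mathcal I_{j+1}[P]|\gtrsim\kappa_{j+1}$ for one of these polynomials $P$.

Suppose that $P$ has the factor $u-b$. By (22), for some $0\le i\le j-1$ the function $W(b,p)=\mathcal I_j[(u-b)u^i]$ satisfies
$$|\nabla_pW|\gtrsim\kappa_{j+1},\qquad|W|\lesssim\kappa_j,\qquad|\partial_bW|=|\mathcal I_j[u^i]|\le\kappa_j$$
at $(b,p)$. By (G1), the function $\partial_bW$ is $\frac15$-Hölder in $b$, the gradient $\nabla_pW$ is Lipschitz in $b$, and $W$ is $C^2$ in $p$. All three bounds are $O(H)$.

Let $b_0$ be the point nearest to $b$ in a grid of mesh $\kappa_j^{5/6}$ in $[0,3]$. Then for all $|p'-p|\le\kappa^2$,
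$$|W(b_0,p')|\lesssim H\kappa_j,\qquad|\nabla_pW(b_0,p')|\gtrsim\kappa_{j+1}.\tag{23}$$

For fixed $a,b_0,i,j$, the set of $p'$ satisfying (23) has area $O(H^2\kappa_j\kappa_{j+1}^{-2})$. To see this, cover the disc by squares of side $c\kappa_{j+1}/H$. On each square that meets the set, one partial derivative of $W$ has modulus $\gtrsim\kappa_{j+1}$ throughout. The set therefore meets each segment in that direction in length $O(H\kappa_j/\kappa_{j+1})$.

Put into $E$ all $(a,p')$ that satisfy (23) for some $b_0,i,j$. Their measure is
$$\lesssim\sum_jH^2\kappa_j^{1/6}\kappa_{j+1}^{-2}=\sum_jH^2\kappa_{j+1}^3\lesssim\eta .$$
If $P$ has the factor $u-a$, exchange the roles of $a$ and $b$. This defines $E'$.

*Case 2: $D_r\le\kappa_r$.*

Then $D_r\le2\kappa_r$ at $(a,b,p')$ for all $|p'-p|\le\kappa^2$. Add to $E$ the exceptional set in (G2). It now suffices to prove the following for each fixed $p'$: the porous $a$ for which $D_r\le2\kappa_r$ for some $b\in[a+\frac12,a+2]$ lie in a set of measure $O(\eta)$. We then add these sets to $E$ as well.

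Write $B=B_r(\cdot,p')$. Fix $q$-adic intervals $I\ni a$ and $I'\ni b$ of length $\eta$, with left endpoints $a_0$ and $b_0$. Let $P$ be the polynomial of degree $r=2d+1$ with
$$P(a_0)=1,\qquad P(b_0)=0,\qquad P'(u)=\mathrm{const}\cdot(u-a_0)^d(u-b_0)^d.$$
Its coefficients are bounded, and $P'=O(\eta^d)$ on $I\cup I'$. Integration by parts on $[a_0,a]$ and $[b_0,b]$ gives
$$\int_a^bP\,dB=\int_{a_0}^{b_0}P\,dB-B(a)+B(a_0)+O(H\eta^{d+1}).$$
The left side is $O(\eta^{d+1})$. So $B(a)$ lies in an interval $\mathcal J$ of length $O(H\eta^{d+1})$ that depends only on $I,I',p'$.

We finish with the usual mean porosity count (compare [KR]). Call a $q$-adic interval $I''$ of generation $j\in(n,dn]$ *split* if $\operatorname{gap}_{Z^r\tau}(TI'';x_{p'},X)\ge1/N$. The images under $B$ of its first and last children are then at distance at least $\eta^{d/2}/N>|\mathcal J|$. So the image of one of these children misses $\mathcal J$; mark that child.

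Let $a$ be uniform in $I$, and reveal its $q$-adic digits one at a time. The process
$$(1-1/q)^{-(\text{number of split intervals passed})}\cdot1_{\{\text{no marked child entered}\}}$$
is a martingale of mean $1$. A porous $a$ with $B(a)\in\mathcal J$ passes at least $c_0(d-1)n$ split intervals and enters no marked child. By (19), such points have measure at most $\eta\cdot q^{-2n}=\eta^3$ in $I$. There are $O(\eta^{-2})$ pairs $(I,I')$, so the total measure is $O(\eta)$. ∎

Let $\chi_0$ be an even smooth function that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Put $\chi(s)=(\chi_0(s)-\chi_0(2s))1_{s>0}$, and define
$$A_T(f,g)(\xi)=\int_M\int_{\mathbb R}\chi(s/T)\,e(-\xi S_s\tau(x))\,f(\phi_sx)\overline{g(x)}\,ds\,d\mu(x).$$
For a finite family $f=(f_Q)$ of smooth functions, put
$$|f|=\Big(\sum_Q|f_Q|^2\Big)^{1/2},\qquad\|f\|_{(T)}=\max_{i+j\le3}\ \sup_M\big|(Y/T)^iZ^jf\big|.$$

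**Proposition 8.** *For every compact $J\subset\mathbb R\setminus\{0\}$ and all large $N$, uniformly in the families $f$ and $g$,*
$$\sum_Q\|A_T(f_Q,g_Q)\|_{L^1(J)}\lesssim_JN^{-2}\,\|f\|_\infty\|g\|_\infty+T^{-1/4}\,\|f\|_{(T)}\|g\|_{(T)}.$$

*Proof.* Let $\omega$ be a smooth probability density supported in $|p|<1$. By invariance of $\mu$, the function $A_T(f_Q,g_Q)(\xi)$ is the integral against $\omega(p)\,dp\,d\mu(x)$ of
$$T\int_0^1\!\!\int_0^3\chi(b-a)\,e\big(-\xi\sqrt T\,\Phi_{a,b}(p)\big)\,f_Q(\phi_{bT}x_p)\,\overline{g_Q(\phi_{aT}x_p)}\,db\,da.\tag{24}$$

For fixed $x,p$ and any $\alpha,\beta\in L^2[0,3]$, we have
$$T\int_{\mathbb R}\Big|\iint\chi(b-a)\,e\big(-\xi\sqrt T\,\Phi_{a,b}(p)\big)\,\beta(b)\overline{\alpha(a)}\,db\,da\Big|\,d\xi\lesssim\|\alpha\|_2\|\beta\|_2.\tag{25}$$
Indeed, $\sqrt T\,\Phi_{a,b}=t(b)-t(a)$, where $t(u)=S_{uT}\tau(x_p)$ satisfies $t'\asymp T$. Fourier inversion for $\chi$ separates the variables $a$ and $b$. Then (25) follows from Cauchy–Schwarz in $\xi$ and Plancherel in the variable $t$.

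By (25) and Cauchy–Schwarz in $Q$, the points $x$ that are not good contribute $O(N^{-26})\|f\|_\infty\|g\|_\infty$.

Fix a good $x$. Let $\chi_1(a,p)$ and $\chi_2(b,p)$ be the convolutions in $p$ of $1_E$ and $1_{E'}$ with $\kappa^{-4}\omega(\cdot/\kappa^2)$. Insert
$$1=\chi_1+(1-\chi_1)\chi_2+(1-\chi_1)(1-\chi_2)$$
into (24). For fixed $p$, each term is a function of $a$ times a function of $b$. By (25), the first two terms contribute
$$O\big(|E|^{1/2}+|E'|^{1/2}\big)\|f\|_\infty\|g\|_\infty=O(N^{-2})\|f\|_\infty\|g\|_\infty .$$

On the support of the third term, $|\nabla\Phi_{a,b}|\ge\kappa/2$ by Lemma 7. The derivatives of $\Phi_{a,b}$ of orders $1$ to $4$ are $O(H)=O(\kappa^{-1})$, and each derivative of $\chi_1$ or $\chi_2$ costs $\kappa^{-2}$. So each integration by parts in $p$ gains a factor $O_J(T^{-1/2}\kappa^{-3})$. After three of them, the sum over $Q$ is at most
$$C_J\,T\cdot T^{-3/2}\kappa^{-9}\,\|f\|_{(T)}\|g\|_{(T)}$$
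for each $\xi\in J$. Since $\kappa\ge T^{-1/100}$, this proves the proposition. ∎

## 6. Proof of Theorem 1

We use induction on $\nu$. If $\nu=1$ and $X$ is Diophantine, Fourier series give alternative 1 for every $\tau$.

Let $\nu\ge2$. Let $M'$ be the quotient of $M$ by the central torus of Section 2. Let $\pi$ be the projection to the maximal torus factor, which has dimension at least $2$. We impose the following conditions on $X$. Each has full measure and none depends on $\tau$.

* The nilflow is uniquely ergodic, $X\in\bigcup_L\mathcal D_L$, and $X$ satisfies the first bound in (5) and Proposition 6.
* The theorem holds for the projection of $X$ to $M'$.
* The ratio $\alpha$ of the first two coordinates of $\pi_*X$ satisfies $\operatorname{dist}(l\alpha,\mathbb Z)\gtrsim l^{-1-1/200}$ for integers $l\ge1$.

If $\tau=\tau'+Xu$ with $\tau'>0$ and $u$ smooth, then $x\mapsto h'_{u(x)}(x)$ is a smooth conjugacy from $h_t$ to the flow $h_t'$ of $X/\tau'$. Since nilflows have non-constant eigenfunctions, the two alternatives exclude each other.

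### 6.1. Absolute continuity when (20) holds

For smooth $f,g$, let $\varrho_{f,g}$ be the spectral measure defined by $\langle f\circ h_t,g\rangle_{\tau\mu}=\int e(\xi t)\,d\varrho_{f,g}(\xi)$. Put
$$\varrho^T_{f,g}(\xi)=\int_M\int_{\mathbb R}\chi_0(s/T)\,e(-\xi S_s\tau(x))\,(\tau f)(\phi_sx)\,\overline{(\tau g)(x)}\,ds\,d\mu(x).$$
We have $h_tx=\phi_sx$ when $t=S_s\tau(x)$. This change of variable shows that $\varrho^T_{f,g}\to\varrho_{f,g}$ as tempered distributions. Moreover,
$$\varrho^T_{f,g}-\varrho^{T/2}_{f,g}=A_T(\tau f,\tau g)+\overline{A_T(\tau g,\tau f)}.\tag{26}$$

By Proposition 8, the sequence $\varrho^T_{f,g}$ converges in $L^1(J)$ for every compact $J\subset\mathbb R\setminus\{0\}$. So $\varrho_{f,g}$ is absolutely continuous away from $0$. By ergodicity, only the constants contribute an atom at $0$. Smooth functions are dense, so the spectrum is absolutely continuous on the complement of the constants. From now on $\varrho_{f,g}$ also denotes the density on $\mathbb R\setminus\{0\}$.

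### 6.2. Infinite Lebesgue multiplicity when (20) holds

Fix $J$ and an integer $l\ge1$. We show that the spectral multiplicity is at least $l$ at almost every point of $J$.

Let $\Delta$ be a small cube of codimension one in the maximal torus, transverse to the linear flow. For small $t_0$, the map $(x,t)\mapsto h_tx$ embeds $\pi^{-1}\Delta\times[0,t_0]$ in $M$. In these coordinates $\tau\mu=\beta\times dt$, where $\beta$ is the flux measure of $X$. The measure $\pi_*\beta$ is a multiple of Lebesgue measure on $\Delta$.

Choose a non-zero real $\zeta\in C_c^\infty(0,t_0)$. Its Fourier transform is analytic, so it vanishes only on a null set. Choose real orthonormal functions $u_1,\dots,u_l$ in $C_c^\infty$ of the open unit cube. Tile $\Delta$ by cubes $Q$ of side $\delta\asymp T^{-1-1/100}$, and transplant $u_i$ affinely to a function $u_{Q,i}$ on $Q$. Define
$$f_{Q,i}(h_tx)=u_{Q,i}(\pi x)\,\zeta(t)$$
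in the flow box, and $f_{Q,i}=0$ elsewhere.

By the condition on $\alpha$, the return time of the linear flow from $Q$ to $Q$ is $\gtrsim\delta^{-200/201}$, which is much larger than $T$. Hence only a single passage through the box contributes to $\varrho^T$. With $\beta_Q=\beta(\pi^{-1}Q)$, this gives
$$\varrho^T_{f_{Q,i},f_{Q,j}}=1_{i=j}\,\beta_Q\,|\hat\zeta|^2.$$

The rapidly varying factor of $f_{Q,i}$ is a function on the maximal torus, so it is $Z$-invariant. The supports for different $Q$ are disjoint. Therefore the family $(\tau f_{Q,i})_Q$ has bounded supremum norm, and its norm $\|\cdot\|_{(T')}$ is $O(T^{3/100})$ for all $T'\ge T$. Summing (26) over dyadic $T'>T$ and using Proposition 8, we get
$$\sum_Q\sum_{i,j}\big\|\varrho_{f_{Q,i},f_{Q,j}}-1_{i=j}\beta_Q|\hat\zeta|^2\big\|_{L^1(J)}\lesssim_{J,l}1/N.$$

The sum $\sum_Q\beta_Q$ is a fixed positive number. So for some $Q$, the $l\times l$ matrix $\beta_Q^{-1}(\varrho_{f_{Q,i},f_{Q,j}})$ is within $O(1/N)$ of $|\hat\zeta|^2\,\mathrm{Id}$ in $L^1(J)$. It is therefore invertible outside a subset of $J$ whose measure tends to $0$ as $N\to\infty$.

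At almost every $\xi$, this matrix is a Gram matrix of $l$ vectors in the fibre of the spectral decomposition over $\xi$. So the fibre has dimension at least $l$ for Lebesgue-almost every $\xi\in J$. As $J$ and $l$ are arbitrary, alternative 2 holds.

### 6.3. The case $\sigma_X(\tau-\Pi\tau)=0$

By Lemma 2, $\tau-\Pi\tau$ is a smooth coboundary. We may therefore assume that $\tau=\Pi\tau$. The spaces $L^2_\lambda$ are then orthogonal in $L^2(\tau\mu)$ and invariant under $h_t$, and $L^2_0$ corresponds to a time-change on $M'$.

If that time-change satisfies alternative 1, so does $h_t$. Otherwise it has countable Lebesgue spectrum, by induction. It then suffices to show that the spectrum on each $L^2_\lambda$ with $\lambda\ne0$ is absolutely continuous.

Let $f\in L^2_\lambda$ be smooth and let $t\ge1$. Define $s=s(x,t)$ by $S_s\tau(x)=t$, and put $R_j=S_s(Y^j\tau)(x)$ for $j=1,2$. Since $Z\tau=0$,
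$$Ys=-R_1/(\tau\circ h_t),\qquad YR_1=R_2+\big((Y\tau)\circ h_t\big)\,Ys.$$
With $\mathcal Y=Y+2\pi ik_\lambda t$, we obtain
$$\mathcal Y(f\circ h_t)=(Yf)\circ h_t+2\pi ik_\lambda(t-s)\,f\circ h_t-R_1\,(Xf/\tau)\circ h_t.$$
The functions $Yf$ and $Xf/\tau$ also lie in $L^2_\lambda$, so this identity can be applied a second time. Since $t-s=S_s(\tau-1)$, it follows that $|\mathcal Y^j(f\circ h_t)|\lesssim(1+\Theta)^2$ for $j\le2$, where
$$\Theta=\max_{0\le s'\le t/\min\tau}\big(|S_{s'}(\tau-1)|+|S_{s'}(Y\tau)|+|S_{s'}(Y^2\tau)|\big).$$

The three integrands have mean zero. Applying (5) on a grid of mesh $t^{2/3}$ gives $\|\Theta\|_2^2\lesssim t^{4/3}+t^{1/3}\cdot t\lesssim t^{4/3}$. Now write $(2\pi ik_\lambda t)^2=(\mathcal Y-Y)^2$, and move each $Y$ onto $\tau f$ by integration by parts. This gives
$$|\langle f\circ h_t,f\rangle_{\tau\mu}|\lesssim t^{-2}\,t^{4/3}=t^{-2/3}.$$
The correlation is square integrable, so the spectral measure of $f$ is absolutely continuous. This completes the induction and the proof of Theorem 1. ∎
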